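\documentclass{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RE}{\mathrm{Re}\,}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\dc}{d^c}
\newcommand{\im}{\sqrt{-1}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\set}[1]{\left\{#1\right\}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title[A characterization of fibred K\"ahler manifolds]{A characterization of fibred K\"ahler manifolds by bounded harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a Galois covering of a compact K\"ahler manifold whose deck group is non-elementary hyperbolic, or is a discrete Zariski dense subgroup of a semisimple Lie group. We prove that its bounded harmonic functions are all pluriharmonic exactly when it maps properly onto a Riemann surface. The same condition decides whether the associated boundary lamination carries a directed positive pluriharmonic current. For universal coverings we obtain a classification with no assumption on the group.
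\end{abstract}

\maketitle

\section{Introduction}

On a complete K\"ahler manifold, a harmonic function of finite energy is pluriharmonic (\cite{Gromov1989,Li1990}). Together with an $L^2$ version of the Castelnuovo-de Franchis theorem, this fact produces holomorphic maps onto Riemann surfaces, and it underlies many restrictions on K\"ahler groups (\cite{Gromov1989,NR1995,DG2005,DP2019}). Functions of finite energy are scarce, however: the unit ball of dimension at least two, with its invariant metric, has only the constants. Bounded harmonic functions are much more common, since nonconstant ones exist on every non-amenable Galois covering of a compact manifold (Lyons-Sullivan~\cite{LS1984}). This leads to the following question: \textit{on which coverings of a compact K\"ahler manifold is every bounded harmonic function pluriharmonic?} In this paper, we answer it for all universal coverings, and for Galois coverings whose deck groups belong to two large classes.

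The question has a counterpart for laminations. A compact lamination by Riemann surfaces always carries a directed positive $d\dc$-closed current (\cite{Garnett1983}, see also \cite{BS2002}). For leaves of higher dimension such a current need not exist (see \cite{FSW2011}), and one would like to know when it does.

Let $X\to M$ be a connected Galois covering of a compact K\"ahler manifold with deck group $\Gamma$, and let $\Gamma$ act by homeomorphisms on a compact metrizable space $Z$. A \emph{harmonic family} on $Z$ is a family $(\nu_x)_{x\in X}$ of Borel probability measures such that $\gamma_*\nu_x=\nu_{\gamma x}$ for all $\gamma\in\Gamma$ and
\begin{equation}\label{eqn:Poisson integral}
u_\varphi(x)=\int_Z\varphi\,d\nu_x
\end{equation}
is harmonic for every continuous $\varphi:Z\to\RR$. We call it a \emph{pluriharmonic family} if each $u_\varphi$ is pluriharmonic. A pluriharmonic family is the disintegration of a normalized positive $d\dc$-closed current directed by the lamination $\Gamma\backslash(X\times Z)$. We will consider the following pairs $(\Gamma,Z)$.
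\begin{itemize}
\item[(A)] $\Gamma$ acts properly and isometrically on a proper geodesic Gromov hyperbolic space $Y$. The boundary $Z=\partial Y$ is nonempty and has no finite $\Gamma$-orbit.
\item[(B)] $\Gamma$ is a discrete Zariski dense subgroup of a nontrivial connected semisimple Lie group $G$ with trivial center and no compact factor. The space $Z=G/P$ is the quotient by a minimal parabolic subgroup.
\end{itemize}
Class (A) contains all non-elementary hyperbolic and relatively hyperbolic groups. In class (B) there is no restriction on the rank or on the covolume.

\begin{theorem}\label{thm:main1}
Let $X$ be a Galois covering of a compact K\"ahler manifold $M$ with deck group $\Gamma$, and let $(\Gamma,Z)$ be as in \textup{(A)} or \textup{(B)}. Then the following are equivalent:
\begin{enumerate}
\item every bounded harmonic function on $X$ is pluriharmonic;
\item there is a pluriharmonic family on $Z$;
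\item $X$ admits a proper holomorphic map onto a Riemann surface.
\end{enumerate}
In this case there is a $\Gamma$-equivariant proper holomorphic map $X\to\Sigma$ with connected fibers onto a Riemann surface. It descends to a fibration of $M$ over the compact curve $\Gamma\backslash\Sigma$, and every bounded harmonic function on $X$ is pulled back from $\Sigma$.
\end{theorem}

In particular, condition (1) does not depend on the K\"ahler metric of $M$. If $X$ is Stein and $\dim X\geq2$, then the lamination $\Gamma\backslash(X\times Z)$ carries no nonzero directed positive $d\dc$-closed current. Discreteness is needed in (B). Indeed, an irreducible cocompact lattice of the bidisc acts on the circle through the first factor, and the Poisson kernel of that factor gives a pluriharmonic family, although (3) fails.

The $L^2$ arguments cited above integrate by parts on $X$, and this is not available for functions of infinite energy. We will use a flow in its place. To two positive pluriharmonic functions $u$ and $v$ we attach a vector field which preserves the measure $uv\,\omega^n$, keeps $v$ constant and increases $\log u$ at a rate proportional to $\abs{\partial\log u\wedge\partial\log v}^2$. When $u$ and $v$ are two densities of a pluriharmonic family, the ergodic theorem shows that $uv$ grows exponentially along typical orbits unless this rate vanishes (Section~\ref{subsec:vector field}). On the other hand, these orbits keep returning to a subset of $\Gamma$ of polynomial growth, where $uv$ is subexponential (Section~\ref{subsec:growth}). Such subsets are the strips of Kaimanovich~\cite{Kaimanovich2000}, who used them to identify Poisson boundaries.

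\medskip

When pluriharmonic functions on $X$ have single-valued conjugates, no assumption on the group is needed. We denote the unit disc by $\DD$.

\begin{theorem}\label{thm:main2}
Let $X$ be a Galois covering of a compact K\"ahler manifold $M$ with deck group $\Gamma$ and $H^1(X,\RR)=0$, for instance the universal covering. Suppose that every bounded harmonic function on $X$ is pluriharmonic and that one of them is nonconstant. Then there are a homomorphism $\rho:\Gamma\to\Aut(\DD)$ and a $\rho$-equivariant surjective holomorphic map $\Phi:X\to\DD$ such that
\begin{enumerate}
\item the bounded harmonic functions on $X$ are exactly the pull-backs by $\Phi$ of those on $\DD$;
\item $\rho(\Gamma)$ is a cocompact Fuchsian group and $\ker\rho$ is amenable.
\end{enumerate}
\end{theorem}

Conversely, conclusion (1) implies the hypotheses on harmonic functions. By \cite{LS1984} we also get the following. If $\pi_1(M)$ is neither amenable nor an extension of a cocompact Fuchsian group by an amenable group, then for every K\"ahler metric on $M$ the universal covering carries a bounded harmonic function which is not pluriharmonic.

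The appearance of the disc in Theorem~\ref{thm:main2} is a form of the embedding theorem of Wermer and Hoffman for logmodular algebras (\cite{Wermer1960,Hoffman1962}). We will give a direct proof, which also yields the equivariance. Our results leave open the case of a Galois covering with $H^1(X,\RR)\neq0$ whose deck group is outside (A) and (B).

\medskip

In Section~\ref{sec:families} we study the densities of a pluriharmonic family and show that almost every two of them define the same foliation (Proposition~\ref{prop:dependence}). The two theorems are proved in Section~\ref{sec:proofs}.


\section{Pluriharmonic families and the foliation defined by their densities}\label{sec:families}

Throughout this section, $(M,\omega)$ is a compact K\"ahler manifold of dimension $n$ and $X$ is a connected Galois covering with deck group $\Gamma$. The lifted metric is also denoted by $\omega$ and its distance by $d$. We put $\dc=\frac{\im}{2}(\bar\partial-\partial)$, so that
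\begin{equation*}
d\dc f=\im\,\partial\bar\partial f\;,\qquad df\wedge\dc f=\im\,\partial f\wedge\bar\partial f\;.
\end{equation*}
A function $u$ is harmonic if and only if $d\dc u\wedge\omega^{n-1}=0$.

We fix a point $o\in X$ and a symmetric word length $\abs{\gamma}$ on the finitely generated group $\Gamma$. By the \v Svarc-Milnor lemma, $\abs{\gamma}\leq C(1+d(o,\gamma o))$. The gradient estimate of Cheng-Yau~\cite{CY1975} gives a constant $C_0$ such that
\begin{equation}\label{eqn:Harnack}
\abs{d\log u}\leq C_0
\end{equation}
for every positive harmonic function $u$ on $X$.

\subsection{Densities of a harmonic family}
Let $(\nu_x)$ be a harmonic family on $Z$ and put $\nu=\nu_o$. A bounded pointwise limit of harmonic functions is harmonic, and the convergence is locally smooth. Hence $u_\varphi$ is harmonic for every bounded Borel function $\varphi$, and it is pluriharmonic if the family is. From \eqref{eqn:Harnack} we have
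\begin{equation}\label{eqn:Harnack for measures}
\nu_x\leq e^{C_0d(x,y)}\nu_y\quad\text{for all $x,y\in X$.}
\end{equation}
In particular $\Gamma$ preserves the class of $\nu$. The next lemma is essentially contained in \cite{Garnett1983}.

\begin{lemma}\label{lem:densities}
Let $\Gamma$ act on a nonempty compact metrizable space $Z$.
\begin{enumerate}
\item There is a harmonic family on $Z$.
\item Let $(\nu_x)$ be a pluriharmonic family. Then there are an invariant Borel set $Z_0\subset Z$ of full measure and positive pluriharmonic functions $k_z$ on $X$, depending in a Borel way on $z\in Z_0$, such that $k_z(o)=1$ and
\begin{equation}\label{eqn:cocycle}
d\nu_x(z)=k_z(x)\,d\nu(z)\;,\qquad k_{\gamma z}(\gamma x)=\frac{k_z(x)}{k_z(\gamma^{-1}o)}\;.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $z_0\in Z$ and a smooth compactly supported function $\chi\geq0$ with $\sum_\gamma\chi(\gamma^{-1}x)=1$. The probability measures $\mu_x=\sum_\gamma\chi(\gamma^{-1}x)\delta_{\gamma z_0}$ are equivariant. Let $p_t$ be the heat kernel of $X$, which has total mass $1$ because the Ricci curvature is bounded. Then
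\begin{equation*}
\mu_x^T=\frac1T\int_0^T\int_Xp_t(x,y)\,\mu_y\,dy\,dt
\end{equation*}
is again an equivariant family of probability measures. For continuous $\varphi$, the function $x\mapsto\int\varphi\,d\mu^T_x$ is bounded by $\sup\abs{\varphi}$ and its Laplacian is bounded by $2\sup\abs{\varphi}/T$. By elliptic estimates and a diagonal argument over a countable dense set of functions $\varphi$, the families converge to a harmonic family along a sequence $T\to\infty$.

(2) Take an increasing sequence of finite Borel partitions which generates the Borel $\sigma$-algebra. Let $A_j(z)$ be the cell of the $j$-th partition containing $z$. For almost every $z$, all the functions
\begin{equation*}
k_z^j(x)=\frac{\nu_x(A_j(z))}{\nu(A_j(z))}
\end{equation*}
are defined, positive and pluriharmonic, with $k^j_z(o)=1$. For each $x$ they converge almost everywhere to $d\nu_x/d\nu$, by the martingale convergence theorem. Apply this to a countable dense set of points $x$. By \eqref{eqn:Harnack}, for almost every $z$ the convergence is locally uniform on $X$, so the limit $k_z$ is positive and pluriharmonic. The second identity in \eqref{eqn:cocycle} holds almost everywhere because $\gamma_*\nu_x=\nu_{\gamma x}$. It remains to remove a countable union of null sets together with their translates.
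\end{proof}

We will write $\theta_z=\partial\log k_z$. These $(1,0)$-forms are uniformly bounded and satisfy $\gamma^*\theta_{\gamma z}=\theta_z$.

\subsection{Strips and degeneration of measures}
The assumptions (A) and (B) will be used only through the following lemma. Its first step is a maximum principle argument going back to Furstenberg~\cite{Furstenberg1963}, and the sets $S_R$ are taken from \cite{Kaimanovich2000}.

\begin{lemma}\label{lem:strips}
Let $(\Gamma,Z)$ be as in \textup{(A)} or \textup{(B)}, and let $(\nu_x)$ be a harmonic family on $Z$.
\begin{enumerate}
\item There are subsets $S_R(z,z')\subset\Gamma$, $R=1,2,\ldots$, which increase with $R$ and depend in a Borel way on $(z,z')\in Z\times Z$, with the following properties. We have $S_R(\gamma z,\gamma z')=\gamma S_R(z,z')$. The union $\bigcup_RS_R(z,z')$ is nonempty for $\nu\times\nu$-almost every pair. For constants $C_R$ and $N$ independent of the pair,
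\begin{equation}\label{eqn:polynomial growth}
\#\set{\gamma\in S_R(z,z'):\abs{\gamma}\leq r}\leq C_R(1+r)^N\;.
\end{equation}
\item If $\gamma_j$ are distinct elements of $\Gamma$, then every weak limit of $(\gamma_j)_*\nu$ is singular with respect to $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let us call $W\subset Z$ \emph{small} if it is a point in case (A), or an irreducible proper Zariski closed subset in case (B). We first show that small sets are $\nu$-null.

Suppose not. Let $\mathcal W$ be the collection of small sets whose dimension is the least dimension of a small set of positive measure. Two distinct members of $\mathcal W$ meet in a null set. So for each $\delta>0$ only finitely many of them have $\nu(W)\geq\delta$. Put
\begin{equation*}
m=\sup\set{\nu_x(W):x\in X,\ W\in\mathcal W}>0\;.
\end{equation*}
By equivariance we may restrict $x$ to a compact set. By \eqref{eqn:Harnack for measures} we may then restrict $W$ to a finite collection. Hence the supremum is attained at some $(x,W)$, and the harmonic function $x\mapsto\nu_x(W)$ is constant. It follows that $\nu(\gamma W)=m$ for all $\gamma$, so $W$ has finitely many translates. In case (A) this contradicts the assumption. In case (B), the union of the translates is a proper Zariski closed set invariant under $\Gamma$, hence under $G$, which is impossible.

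(1) In case (A), almost every pair consists of distinct points. Let $E(z,z')\subset Y$ be the union of the geodesics joining them. It lies within a uniform distance of any one of these geodesics. In case (B), the flags which are not opposite to a given flag form a proper Zariski closed set, so almost every pair is opposite. Let $E(z,z')$ be the maximal flat determined by such a pair in the symmetric space $Y$ of $G$. In both cases fix $y_0\in Y$ and put
\begin{equation*}
S_R(z,z')=\set{\gamma\in\Gamma:\mathrm{dist}_Y(\gamma y_0,E(z,z'))\leq R}\;.
\end{equation*}
For the remaining pairs let $S_R(z,z')$ be empty.

Only \eqref{eqn:polynomial growth} needs a proof. If $\abs{\gamma}\leq r$, then $\gamma y_0$ is within distance $Cr$ of $y_0$. The part of the $R$-neighborhood of $E(z,z')$ within that distance of $y_0$ is covered by $O((1+r)^N)$ balls whose radius depends only on $R$. Here $N=1$ in case (A), and $N$ is the real rank of $G$ in case (B). Since the action on $Y$ is proper, each of these balls contains $\gamma y_0$ for a bounded number of elements $\gamma$.

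(2) In case (A), after passing to a subsequence there are points $z_\pm\in Z$ such that $\gamma_jz\to z_+$ for all $z\neq z_-$. Since $\nu$ has no atom, the limit of $(\gamma_j)_*\nu$ is the Dirac mass at $z_+$.

In case (B), the sequence leaves every compact subset of $G$. After passing to a subsequence, some simple root tends to infinity on its Cartan projection. The Cartan decomposition then gives a proper parabolic subgroup $Q\supset P$, a point $q\in G/Q$ and a proper Zariski closed set $W\subset Z$ such that the image of $\gamma_jz$ in $G/Q$ tends to $q$ for every $z\notin W$ (see \cite{BQ2016}). Since $\nu(W)=0$, the limit of $(\gamma_j)_*\nu$ is carried by the fiber of $Z\to G/Q$ over $q$. This fiber is a proper Zariski closed set, hence $\nu$-null.
\end{proof}

\subsection{Growth of the product of two densities}\label{subsec:growth}
For the rest of this section, $(\Gamma,Z)$ is as in (A) or (B) and $(\nu_x)$ is a pluriharmonic family. A single density $k_z$ may grow exponentially along a strip. The product of the two densities attached to the strip cannot.

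\begin{lemma}\label{lem:subexponential}
For $\nu\times\nu$-almost every $(z,z')$, every $R$ and every $\varepsilon>0$,
\begin{equation}\label{eqn:series}
\sum_{\gamma\in S_R(z,z')}k_z(\gamma o)\,k_{z'}(\gamma o)\,e^{-\varepsilon\abs{\gamma}}<\infty\;.
\end{equation}
\end{lemma}

\begin{proof}
It is enough to treat a fixed $R$ and a fixed $\varepsilon$. Let $B$ be the set of pairs for which $S_R$ contains the identity. Then $\gamma\in S_R(z,z')$ if and only if $(z,z')\in\gamma B$. By \eqref{eqn:cocycle}, the integral of the series over $B$ with respect to $\nu\times\nu$ equals
\begin{align*}
\sum_{\gamma\in\Gamma}e^{-\varepsilon\abs{\gamma}}(\nu_{\gamma o}\times\nu_{\gamma o})(B\cap\gamma B)
&=\sum_{\gamma\in\Gamma}e^{-\varepsilon\abs{\gamma}}(\nu\times\nu)(\gamma^{-1}B\cap B)\\
&=\int_B\sum_{\gamma\in S_R(z,z')}e^{-\varepsilon\abs{\gamma}}\,d\nu(z)\,d\nu(z')\;.
\end{align*}
This is finite by \eqref{eqn:polynomial growth}, so \eqref{eqn:series} holds almost everywhere on $B$. The set of pairs satisfying \eqref{eqn:series} is $\Gamma$-invariant, by \eqref{eqn:cocycle} and the triangle inequality for the word length. Hence \eqref{eqn:series} holds almost everywhere on $\bigcup_\gamma\gamma B$. Outside this union the sum is empty.
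\end{proof}

\subsection{A measure preserving vector field}\label{subsec:vector field}
Suppose that $n\geq2$, and let $u$ and $v$ be positive pluriharmonic functions on $X$. Consider the real $(2n-1)$-form
\begin{equation*}
\Upsilon=\dc u\wedge d\log v\wedge\dc v\wedge\omega^{n-2}\;.
\end{equation*}
Each of its factors is closed, so $d\Upsilon=0$. Define a real vector field $V$ by
\begin{equation*}
\iota_V(uv\,\omega^n)=\Upsilon\;.
\end{equation*}
Equivalently,
\begin{equation*}
\iota_V\omega^n=\dc\log u\wedge d\log v\wedge\dc\log v\wedge\omega^{n-2}\;.
\end{equation*}
By \eqref{eqn:Harnack}, the length of $V$ is bounded by a constant independent of $u$ and $v$, so $V$ is complete. Its flow preserves the measure $uv\,\omega^n$ because $\Upsilon$ is closed. From the identity $(Vf)\,\omega^n=df\wedge\iota_V\omega^n$ we get $V\log v=0$ and
\begin{equation*}
(V\log u)\,\omega^n=\im\,\partial\log u\wedge\bar\partial\log u\wedge\im\,\partial\log v\wedge\bar\partial\log v\wedge\omega^{n-2}\;.
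\end{equation*}
Therefore
\begin{equation}\label{eqn:rate}
V\log(uv)=c_n\abs{\partial\log u\wedge\partial\log v}^2
\end{equation}
for a constant $c_n>0$.

\begin{proposition}\label{prop:dependence}
For $\nu\times\nu$-almost every $(z,z')$, we have $\partial k_z\wedge\partial k_{z'}\equiv0$ on $X$.
\end{proposition}

\begin{proof}
We may assume $n\geq2$. Let $V_{z,z'}$ be the vector field attached to $u=k_z$ and $v=k_{z'}$. It depends only on $\theta_z$, $\theta_{z'}$ and $\omega$, so $\gamma_*V_{z,z'}=V_{\gamma z,\gamma z'}$. The flows of these fields define a measurable flow $\Psi_t$ on $X\times Z_0\times Z_0$, which fixes $(z,z')$ and commutes with $\Gamma$. It preserves the measure
\begin{equation*}
dm=k_z(x)\,k_{z'}(x)\,\omega^n(x)\,d\nu(z)\,d\nu(z')=\omega^n(x)\,d\nu_x(z)\,d\nu_x(z')\;.
\end{equation*}
The second expression shows that $m$ is $\Gamma$-invariant and that the induced measure on
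\begin{equation*}
\mathcal N=\Gamma\backslash(X\times Z_0\times Z_0)
\end{equation*}
has total mass $\int_M\omega^n$. Thus $\Psi_t$ descends to a flow on $\mathcal N$ preserving a finite measure.

The function $a(x,z,z')=c_n\abs{\theta_z\wedge\theta_{z'}}^2(x)$ is bounded and descends to $\mathcal N$. Write $\Psi_t(x,z,z')=(x_t,z,z')$. By \eqref{eqn:rate} and Birkhoff's ergodic theorem, the limit
\begin{equation}\label{eqn:Birkhoff}
\bar a(x,z,z')=\lim_{t\to\infty}\frac1t\log\bigl(k_z(x_t)\,k_{z'}(x_t)\bigr)=\lim_{t\to\infty}\frac1t\int_0^ta\circ\Psi_s\,ds
\end{equation}
exists almost everywhere, and $\int_{\mathcal N}\bar a\,dm=\int_{\mathcal N}a\,dm$. We will show that $\bar a=0$ almost everywhere.

Suppose that $\bar a>0$ on a set of positive measure. The sets
\begin{equation*}
A_R=\set{(x,z,z'):d(x,\gamma o)\leq R\text{ for some $\gamma\in S_R(z,z')$}}
\end{equation*}
are $\Gamma$-invariant and increase to a set of full measure. Choose $R$ so that $A_R\cap\set{\bar a>0}$ has positive measure. Apply the Poincar\'e recurrence theorem to $\Psi_1$ on $\mathcal N$. We obtain a point $(x,z,z')$ with $\bar a=\bar a(x,z,z')>0$ such that $(z,z')$ satisfies Lemma~\ref{lem:subexponential} and $(x_j,z,z')\in A_R$ for infinitely many positive integers $j$.

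For these $j$, choose $\gamma_j\in S_R(z,z')$ with $d(x_j,\gamma_jo)\leq R$. Since $V_{z,z'}$ is bounded, there is a constant $C_1>0$ with $\abs{\gamma_j}\leq C_1j$. By \eqref{eqn:Harnack} and \eqref{eqn:Birkhoff}, for large $j$ we have
\begin{equation*}
k_z(\gamma_jo)\,k_{z'}(\gamma_jo)\geq e^{-2C_0R}\,k_z(x_j)\,k_{z'}(x_j)\geq e^{\bar aj/2}\;.
\end{equation*}
For $\varepsilon=\bar a/(4C_1)$, the term of \eqref{eqn:series} indexed by $\gamma_j$ is then at least $e^{\bar aj/4}$. So the terms of a convergent series are unbounded, which is absurd.

Hence $\int_{\mathcal N}a\,dm=0$. Since $a$ is nonnegative and continuous in $x$, the proposition follows from Fubini's theorem.
\end{proof}


\section{Proofs of main results}\label{sec:proofs}

We keep the notation of Section~\ref{sec:families}. The passage from a local fibration to a global one is provided by the following known result.

\begin{theorem}[Napier-Ramachandran~\cite{NR1995}, see also \cite{DG2005}]\label{thm:NR}
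Let $X$ be a connected noncompact complete K\"ahler manifold of bounded geometry. If a nonempty open subset of $X$ admits a proper holomorphic map onto a Riemann surface, then so does $X$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main1}}
In both cases (A) and (B) the group $\Gamma$ is infinite, so $X$ is noncompact. The implication $(1)\Rightarrow(2)$ follows from Lemma~\ref{lem:densities}, because the functions $u_\varphi$ of a harmonic family are bounded.

\medskip

\noindent\textbf{The implication $(2)\Rightarrow(3)$}:
Let $\mathcal U$ be the space of the functions $u_\varphi$ with $\varphi:Z\to\RR$ continuous. It is $\Gamma$-invariant and consists of bounded pluriharmonic functions. Differentiating \eqref{eqn:Poisson integral} under the integral sign and using Proposition~\ref{prop:dependence}, we get
\begin{equation}\label{eqn:dependence}
\partial u\wedge\partial u'=0\quad\text{for all $u,u'\in\mathcal U$.}
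\end{equation}

First we show that every common level set
\begin{equation*}
F_x=\set{y\in X:u(y)=u(x)\text{ for all $u\in\mathcal U$}}=\set{y\in X:\nu_y=\nu_x}
\end{equation*}
is compact. Otherwise there are points $y_j\in F_x$ and distinct elements $\gamma_j\in\Gamma$ such that $d(y_j,\gamma_jo)$ is bounded. By \eqref{eqn:Harnack for measures},
\begin{equation*}
(\gamma_j)_*\nu=\nu_{\gamma_jo}\leq C\nu_{y_j}=C\nu_x\leq C'\nu\;.
\end{equation*}
Any weak limit of $(\gamma_j)_*\nu$ is then a probability measure bounded by $C'\nu$. This contradicts Lemma~\ref{lem:strips}(2).

In particular there is a nonconstant $u\in\mathcal U$. We claim that $du\wedge du'\not\equiv0$ for some $u'\in\mathcal U$. Suppose not. Near a point where $du\neq0$, each $u'\in\mathcal U$ has the form $g(u)$, and
\begin{equation*}
0=d\dc u'=g''(u)\,du\wedge\dc u\;.
\end{equation*}
So $g$ is affine, and by analyticity $\mathcal U$ is spanned by $1$ and $u$. Then each $\gamma\in\Gamma$ acts on $u$ by an affine map preserving the bounded interval $u(X)$. These maps fix the midpoint of the interval. The level set of $u$ at the midpoint is thus nonempty and $\Gamma$-invariant. It is also one of the compact sets $F_x$, a contradiction.

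By Sard's theorem the map $(u,u'):X\to\RR^2$ attains a regular value. Let $L$ be a connected component of the corresponding level set. By \eqref{eqn:dependence}, at a regular point of $(u,u')$ the kernel of its differential is the complex hyperplane $\ker\partial u$. Again by \eqref{eqn:dependence}, the differential of every element of $\mathcal U$ vanishes on this hyperplane. Hence $L$ is a closed subset of some $F_x$, and it is compact.

Consequently $L$ has a neighborhood $U$ diffeomorphic to $L\times\DD$ on which $(u,u')$ is the projection onto the second factor. The closed form $\dc u$ vanishes on the fibers, so it is exact on $U$. Thus $u=\RE f$ for a holomorphic function $f$ on $U$ which is constant on the fibers and has no critical point. After shrinking the disc, $f$ maps $U$ properly onto a domain in $\CC$. Now (3) follows from Theorem~\ref{thm:NR}.

\medskip

\noindent\textbf{The implication $(3)\Rightarrow(1)$}:
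By Stein factorization there is a proper surjective holomorphic map $\pi:X\to\Sigma$ with connected fibers, where $\Sigma$ is a noncompact Riemann surface. Every compact connected analytic subset of $X$ is mapped by $\pi$ to a point. Therefore $\Gamma$ permutes the fibers and acts holomorphically on $\Sigma$. This action is properly discontinuous and cocompact because $\pi$ is proper. So $\pi$ descends to a map $M\to\Gamma\backslash\Sigma$ with connected fibers, and the fibers of $\pi$ have uniformly bounded diameter in $X$.

Let $h$ be a bounded harmonic function on $X$. Since $d\dc(h\,\omega^{n-1})=0$, the direct image $\pi_*(h\,\omega^{n-1})$ is a harmonic function on $\Sigma$. Similarly $\pi_*(\omega^{n-1})$ is a positive constant. The function
\begin{equation*}
Th=\frac{\pi_*(h\,\omega^{n-1})}{\pi_*(\omega^{n-1})}\circ\pi
\end{equation*}
is bounded and pluriharmonic, and on each smooth fiber it equals the mean value of $h$. By \eqref{eqn:Harnack} and the bound on the diameters, there is $c>0$ such that $g\geq c\,Tg$ for every bounded harmonic function $g\geq0$.

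Put $w=h-Th$, so that $Tw=0$. Applying the last inequality to $g=w-\inf w$ gives
\begin{equation*}
w-\inf w\geq-c\inf w\;.
\end{equation*}
Taking the infimum of the left side, we find $\inf w\geq0$. The same argument for $-w$ gives $w=0$. Hence $h=Th$ is pulled back from $\Sigma$. This proves (1) and the last assertions of the theorem. \qed

\begin{remark}
The proof applies to any infinite deck group $\Gamma$ and any compact metrizable $\Gamma$-space whose harmonic families satisfy the two conclusions of Lemma~\ref{lem:strips}. Moreover, \eqref{eqn:polynomial growth} can be replaced by any subexponential bound which is uniform in $(z,z')$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:main2}}
Since $X$ carries a nonconstant bounded harmonic function, it has a Green function. Let $Z$ be its Martin boundary, $k_z$ the Martin kernel normalized at $o$, and $\nu_x=k_z(x)\,d\nu(z)$ the harmonic measure. We will use the following standard facts (see \cite{Ancona1990}). The space $Z$ is a compact metrizable $\Gamma$-space, the map $z\mapsto k_z$ is injective, and $(\nu_x)$ is a harmonic family. Every bounded harmonic function is $u_\varphi$ for a unique $\varphi\in L^\infty(\nu)$, and $\sup\abs{u_\varphi}$ is the essential supremum of $\abs{\varphi}$.

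By hypothesis the family $(\nu_x)$ is pluriharmonic. So by Lemma~\ref{lem:densities}, $k_z$ is pluriharmonic for almost every $z$. Since $H^1(X,\RR)=0$, for such $z$ we have $k_z=\RE F_z$, where $F_z$ is a holomorphic map from $X$ to the right half plane with $F_z(o)=1$.

\medskip

\noindent\textbf{The construction of $\Phi$}:
For $\xi\in T^{(1,0)}_xX$ put
\begin{equation*}
\eta(\xi)=\int_Z\abs{\theta_z(\xi)}^2\,d\nu_x(z)\;.
\end{equation*}
This is a continuous $\Gamma$-invariant semipositive Hermitian form. It does not vanish identically, because there is a nonconstant bounded harmonic function.

If $f:X\to\DD$ is holomorphic, then $f=u_\varphi$ for a complex-valued $\varphi$ with $\abs{\varphi}\leq1$. The Cauchy-Schwarz inequality gives
\begin{equation*}
\abs{df(\xi)}^2=\abs{\int_Z\varphi(z)\,\theta_z(\xi)\,d\nu_x(z)}^2\leq\eta(\xi)\;.
\end{equation*}
Let us apply this to
\begin{equation*}
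f=\frac{F_z-F_z(x)}{F_z+\overline{F_z(x)}}\;,
\end{equation*}
whose differential at $x$ is $\theta_z$. We obtain $\abs{\theta_z(\xi)}^2\leq\eta(\xi)$ for almost every $z$. But $\eta(\xi)$ is the mean value of the left side, so equality holds almost everywhere. Using a countable dense set of vectors $\xi$, we conclude that for almost every $z$,
\begin{equation}\label{eqn:same metric}
\eta=\abs{\theta_z}^2=\frac{\abs{dF_z}^2}{4(\RE F_z)^2}\quad\text{on all of $X$.}
\end{equation}

Thus almost all the maps $F_z$ pull the Poincar\'e metric back to the same nonzero form. Two nonconstant holomorphic maps from $X$ to the disc with this property differ by an automorphism of the disc. Indeed, near a regular point they have the same fibers, so one is the composition of the other with a local holomorphic isometry. This local isometry extends to an automorphism, and the identity theorem applies.

Fix $z_0$ satisfying \eqref{eqn:same metric} and put $\Phi=(F_{z_0}-1)/(F_{z_0}+1)$. Since $\eta$ is invariant, we have $\Phi\circ\gamma=\rho(\gamma)\circ\Phi$ for a homomorphism $\rho:\Gamma\to\Aut(\DD)$. For almost every $z$ there is a point $b(z)\in\partial\DD$ with $F_z=(b(z)+\Phi)/(b(z)-\Phi)$, that is,
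\begin{equation*}
k_z=\mathcal P(\Phi,b(z))\;,\qquad\mathcal P(w,b)=\frac{1-\abs{w}^2}{\abs{b-w}^2}\;.
\end{equation*}
The map $b$ is Borel and injective on a set of full measure, and it is equivariant by \eqref{eqn:cocycle}. The identity $\int_Z\mathcal P(w,b(z))\,d\nu(z)=1$ holds on the open set $\Phi(X)$, hence on $\DD$. So $b_*\nu$ is the normalized Lebesgue measure. Therefore $b$ identifies $(Z,\nu)$ with the circle as a measured $\Gamma$-space, and assertion (1) follows.

If $\Phi(X)\neq\DD$, then the Poincar\'e distance from $\Phi(x)$ to $\DD\setminus\Phi(X)$ is a positive continuous $\Gamma$-invariant function of $x$. It is then bounded below, so $\Phi(X)$ is both open and closed, which is impossible. Hence $\Phi$ is surjective and $\Lambda=\rho(\Gamma)$ acts cocompactly on $\DD$.

\medskip

\noindent\textbf{The discreteness of $\Lambda$}:
By cocompactness, $\Lambda$ preserves neither a point of $\DD$ nor a geodesic. Suppose that it fixes a point $b\in\partial\DD$. Then $-\dc\log\mathcal P(\Phi,b)$ descends to $M$. Its exterior derivative is the nonzero semipositive $(1,1)$-form associated with $\eta$. Wedging with $\omega^{n-1}$ and integrating over $M$ contradicts Stokes' theorem.

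The Lie algebra of the closure of $\Lambda$ is normalized by $\Lambda$. The normalizer of a proper nonzero subalgebra preserves a point of $\overline\DD$ or a geodesic. Therefore $\Lambda$ is either discrete or dense in $\Aut(\DD)$.

We now use three known facts on amenable actions in the sense of Zimmer.
\begin{itemize}
\item[(i)] The action of $\Gamma$ on $(Z,\nu)$ is amenable. This is Zimmer's theorem \cite{Zimmer1978} for the Poisson boundary of a random walk. It applies here because the Lyons-Sullivan discretization identifies $(Z,\nu)$ with such a boundary (\cite{LS1984,Kaimanovich1992}).
\item[(ii)] An action of a countable group is amenable if and only if its orbit equivalence relation is amenable and almost every stabilizer is amenable (\cite{AEG1994}).
\item[(iii)] The action by left translations of a countable dense subgroup of $\Aut(\DD)$ on $\Aut(\DD)$ is not amenable (\cite{CG1985,Zimmer1987}).
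\end{itemize}
The group $\ker\rho$ acts trivially on the circle, so it is amenable by (i) and (ii). By the same facts, the orbit relation of $\Lambda$ on the circle is amenable. A nontrivial element of $\Lambda$ has at most two fixed points, so this action is essentially free, and by (ii) it is amenable. An extension of an amenable action is amenable (\cite{Zimmer1978}). Hence the action of $\Lambda$ on $\Aut(\DD)$, which maps equivariantly onto the circle, is amenable. By (iii), $\Lambda$ is not dense. It is therefore a cocompact Fuchsian group, and assertion (2) is proved. \qed


\end{document}
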